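\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Qab}{\Q^{\rm ab}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Nrd}{{\rm Nrd}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Frob}{{\rm Frob}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\begin{document}

\title{Zeros of Pairs of Quadratic Forms\\ over Cyclotomic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Suppose that $Q_1$ and $Q_2$ are quadratic forms in $n$ variables over a number field $k$, and that we look for a non-trivial common zero. For nonsingular pairs the Hasse principle was proved for $n\ge 9$ by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD}, for $n=8$ by Heath-Brown \cite{HB}, and recently for $n=7$ by Wei \cite{Wei}. When $n$ is 5 or 6 the general results, due to Wittenberg \cite{Wi} and to Morgan and Skorobogatov \cite{MS}, assume the finiteness of Tate--Shafarevich groups.

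All local obstructions disappear when one adjoins roots of unity, since the maximal unramified extension of $\Q_p$ is a $C_1$ field, by a theorem of Lang \cite{La}. An old conjecture of Artin asserts that the maximal cyclotomic field $\Qab$ is itself $C_1$. For two quadratic forms this predicts that five variables are enough. We shall prove this unconditionally.

\begin{theorem}\label{T1}
Any two quadratic forms in $n\ge 5$ variables over a number field $k$ have a non-trivial common zero over $k(\zeta)$, for some root of unity $\zeta$. More generally, if $n\ge 2m+3$ they vanish on a vector space of dimension $m$ defined over such a field.
\end{theorem}

Four variables do not suffice, as one sees by taking anisotropic binary forms over $\Qab$ in disjoint sets of variables. For nonsingular pairs with $n\ge 7$ the existence of a zero follows from the work cited above. Kanevsky \cite{Ka} obtained points over $\Qab$ on cubic surfaces, on the assumption that the Brauer--Manin obstruction is the only one. It should be noted that Theorem \ref{T1} is not a formal consequence of the fact that $\Qab$ has cohomological dimension 1. Indeed Colliot-Th\'el\`ene and Madore \cite{CTM} constructed a field of cohomological dimension 1 over which some nonsingular pair in five variables has no zero.

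We will deduce Theorem \ref{T1} from a result about arbitrary curves.

\begin{theorem}\label{T2}
Let $L$ be a function field in one variable over an algebraic extension of $\Qab$. Then every element of order 2 in $\Br(L)$ is the class of a quaternion algebra. Consequently the period equals the index for every class of 2-power order, and every quadratic form in five variables over $L$ is isotropic.
\end{theorem}

In particular the $u$-invariant of $\Qab(t)$ is 4.

The arithmetic input is a Hasse principle for certain Kummer surfaces. If $E$ is an elliptic curve we write $E^{(d)}$ for its quadratic twist by $d$, and we identify $E^{(d)}[2]$ with $E[2]$. We say that $\delta\in H^1(F,E[2])$ \emph{comes from} $E^{(d)}(F)$ if it lies in the image of the Kummer map.

\begin{theorem}\label{T3}
Let $E_1$ and $E_2$ be modular elliptic curves with non-integral $j$-invariants over a totally real number field $F$, and let $\delta_i\in H^1(F,E_i[2])$. Make the following assumptions.
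\begin{enumerate}
\item[(i)] The image of ${\rm Gal}(\overline{F}/F)$ in $\prod_i\big(E_i[2]\rtimes\GL_2(\Z_2)\big)$, under the map given by the $\delta_i$ and the Tate modules, contains $\prod_i\big(E_i[2]\rtimes\SL_2(\Z_2)\big)$.
\item[(ii)] Both $\delta_1$ and $\delta_2$ vanish at some real place, and at some finite place $w\nmid 6$ where exactly one of the $j$-invariants is integral.
\item[(iii)] For each place $v$ there is a $d_v\in F_v^{\times}$ such that $\delta_i$ comes from $E_i^{(d_v)}(F_v)$ for $i=1,2$.
\end{enumerate}
Then there is a $d\in F^{\times}$ such that $\delta_i$ comes from $E_i^{(d)}(F)$ for $i=1,2$.
\end{theorem}

Results of this kind were proved by Harpaz and Skorobogatov \cite{HS} and by Morgan \cite{Mo}, assuming finiteness of Tate--Shafarevich groups. Over $\Q$ one now has the 2-converse theorem announced by OpenAI \cite{OA}, whose consequences for the Hasse principle are explored by Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk}. We need totally real fields of uncontrolled degree, and we shall therefore produce the necessary Heegner points directly. We reduce them at an inert prime, as in Bertolini and Darmon \cite{BD}, and study the results modulo 2. Our argument is a trace formula version of the method of Ono and Skinner \cite{OS}. The idea of reducing at the least 2-adic valuation also appears in \cite{OA} and in Burungale and Tian \cite{BT}.

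The link between Theorems \ref{T2} and \ref{T3} is geometric. Morgan and Skorobogatov \cite{MS} attach Kummer surfaces to a pair of quadrics, but theirs are defined over $k$ and come from curves of genus 2, so that Heegner points are not available. We begin instead with a degenerate Kummer surface, which can be defined over a totally real field whatever $k$ may be. We then smooth it, carrying along a twisted sheaf of rank 2. The deformation technique is that of de Jong \cite{dJ} and Lieblich \cite{Li1}, \cite{Li2}.

Roots of unity are used in an essential way. Thus we do not settle the Hasse principle for $n=6$ over $k$ itself, and we obtain no bound for the order of $\zeta$.

Sections 2 to 5 contain the geometry. Sections 6 and 7, which are independent of them, give the proof of Theorem \ref{T3}. All our fields have characteristic zero. We write $(a,b)$ for a quaternion class, and $\Q_r$ for the real subfield of the $2^r$-th cyclotomic field, the letter $r$ never denoting a prime.

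\section{Twisted Sheaves}

In this section $\Omega$ is a field of cohomological dimension at most 1. Thus its finite extensions have trivial Brauer group. Over a function field in one variable over $\Omega$ every 3-fold Pfister form is hyperbolic, so that the norm form of any quaternion algebra is universal.

A class $\gamma\in H^2(\cl{X},\mu_2)$ is represented by a gerbe, and a \emph{twisted sheaf} is a coherent sheaf on the gerbe on which $\mu_2$ acts by the sign character. We refer to \cite{Li1} and \cite{Li2} for the basic theory. Over a field, there is a twisted vector space of dimension 2 exactly when the associated Brauer class has index at most 2. The determinant of a twisted bundle of rank 2 is an ordinary line bundle, and we call the bundle \emph{special} if its determinant is trivial.

Let $C$ be a smooth, projective, geometrically connected curve over $\Omega$, let $\Theta$ be a finite set of closed points, and let $\cl{C}$ be the stack obtained by taking the square root of $\Theta$. A class $\gamma$ on $\cl{C}$, or on a scheme over $\cl{C}$, will be called \emph{cyclic} if the geometric inertia groups of its gerbe above $\Theta$ are cyclic of order 4. A generator then acts on the fibre of a special bundle with eigenvalues $i$ and $-i$. Any element of $\Br(\Omega(C))[2]$ which is unramified outside $\Theta$ extends to $\cl{C}$, and has a cyclic lift to $H^2(\cl{C},\mu_2)$. Indeed one may change the inertia group at $\theta\in\Theta$ by adding the Chern class of $\cl{O}(\frac12\theta)$.

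\begin{lemma}\label{curve}
Suppose that $\gamma\in H^2(\cl{C},\mu_2)$ is cyclic, and that its image in $\Br(\Omega(C))$ has index at most 2. Then $\cl{C}$ carries a special bundle. Moreover any two special bundles can be joined by a finite chain, in which consecutive members are the fibres at $0$ and $\infty$ of a special bundle on $\cl{C}\times\proj^1$.
\end{lemma}

We start with any twisted bundle of rank 2. If inertia acts by scalars at a point of $\Theta$ we pass to the kernel of a rank one quotient of the fibre, after which both eigenvalues occur. The determinant now comes from $C$. After tensoring with a line bundle we may take it to be $\cl{O}(D)$, with $D$ effective, reduced and disjoint from $\Theta$. The kernel of a rank one quotient along $D$ is then special. These quotients exist because the residue fields have trivial Brauer group.

Two special bundles are isomorphic at the generic point, and since reduced norms are surjective we can make the isomorphism respect their determinants. They are then lattices in the same space, differing at finitely many points, and we treat these points in turn. Where the local algebra is a division algebra the lattices are totally ordered, so that the determinant fixes the lattice. Where it is split, the lattices with the given determinant correspond to the vertices of one parity in the tree of $\SL_2$, or, at a point of $\Theta$, to its edges. Two vertices at distance 2, or two adjacent edges, are the kernels of two rank one quotients of the fibre of a single larger lattice. The pencil of quotients joining these gives a special bundle on $\cl{C}\times\proj^1$. The lemma follows, since the tree is connected.
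\bigskip

We turn now to surfaces. Let $\cl{B}$ be a smooth irreducible variety over $\Omega$. Let $\Gamma\to\cl{B}$ be a flat projective family of reduced surfaces which are local complete intersections, with a morphism $\Gamma\to C$ that maps no component of a fibre into $\Theta$. Put $\cl{X}=\Gamma\times_C\cl{C}$ and let $\gamma\in H^2(\cl{X},\mu_2)$ be cyclic.

\begin{lemma}\label{surface}
Suppose that the geometric generic fibre of $\Gamma$ is integral, as are its fibres over the geometric points of $\Theta$. Suppose that the geometric generic fibre of $\cl{X}$ carries a twisted line bundle, and that the fibre of $\cl{X}$ at some $b_0\in\cl{B}(\Omega)$ carries a special bundle. Then there is an algebraic stack $\cl{W}$ of finite type, with affine stabilizers, and a smooth morphism $\cl{W}\to\cl{B}$, with the following properties.
\begin{enumerate}
\item[(i)] The generic fibre is geometrically irreducible.
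\item[(ii)] There is an $\Omega$-point above $b_0$.
\item[(iii)] If there is an $\Omega$-point above $b$, then $\cl{X}_b$ carries a twisted sheaf which is locally free of rank 2 outside a finite set.
\end{enumerate}
\end{lemma}

Let $\cl{M}$ be the algebraic stack of torsion-free twisted sheaves $\cl{F}$ of rank 2 on the fibres of $\cl{X}$, with trivialized determinant, which are locally free except at finitely many smooth points. The obstructions to deforming $\cl{F}$ over $\cl{B}$ lie in the trace-free part of ${\rm Ext}^2(\cl{F},\cl{F})$. This is dual to the trace-free part $H(\cl{F})$ of $\Hom(\cl{F},\cl{F}\otimes\omega)$, where $\omega$ is the dualizing sheaf. Hence the open substack $\cl{U}$ on which $H(\cl{F})=0$ is smooth over $\cl{B}$.

By an \emph{$n$-modification} of $\cl{F}$ we mean the kernel of rank one quotients at $n$ distinct smooth geometric points, not above $\Theta$, at which $\cl{F}$ is locally free. This has the same determinant, and it replaces $H(\cl{F})$ by the subspace preserving the chosen lines. A non-zero element of $H(\cl{F})$ does not preserve a general line at a general point of some component. Thus a suitable modification lies in $\cl{U}$ as soon as $n\ge\dim H(\cl{F})$. One can make such modifications over $\Omega$, using closed points. We therefore obtain an $\Omega$-point of $\cl{U}$ above $b_0$. Let $\cl{V}$ be a connected open neighbourhood of it, of finite type, whose sheaves are locally free above $\Theta$. Being smooth, $\cl{V}$ is geometrically irreducible.

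Now work on the geometric generic fibre, and choose one sheaf from each component of the corresponding fibre of $\cl{V}$. We claim that these sheaves lie in a connected family in $\cl{M}$. The components are conjugate over $\overline{\Omega}(\cl{B})$. Thus the sheaves have the same value of $\chi(\cl{F},\cl{F})$, and their eigenbundles have the same degrees on the curve $\Gamma_\theta$ above each geometric point $\theta$ of $\Theta$. Fix a sufficiently negative twisted line bundle $\cl{N}$. A general map $\cl{N}\to\cl{F}$ has only isolated zeros, none of them singular points of the surface, and gives an exact sequence
\[0\to\cl{N}\to\cl{F}\to I_Z\otimes\cl{N}^{-1}\to 0.\]
Along $\Gamma_\theta$ the map takes values in one eigenbundle. Hence $Z$ consists there of reduced points, whose number is determined by the degree of that eigenbundle. The length of the rest of $Z$ is then determined by $\chi(\cl{F},\cl{F})$, which each further point lowers by 4. The subschemes $Z$ with these invariants form a connected family, since the surface and the curves $\Gamma_\theta$ are integral. On scaling the extension class we deform $\cl{F}$ to $\cl{N}\oplus(I_Z\otimes\cl{N}^{-1})$, and the claim follows.

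The dimension of $H(\cl{F})$ is bounded in this connected family, and the $n$-modifications of any one sheaf form an irreducible variety. Hence, for large $n$, those modifications which lie in $\cl{U}$ again form a connected family. Let $\cl{V}_n$ be the stack of $n$-modifications of members of $\cl{V}$. It is smooth and irreducible, and we can choose a large $n$ for which it has an $\Omega$-point above $b_0$. We have shown that its geometric generic fibre maps into a single component of that of $\cl{U}$. This component is therefore Galois-stable, and we may take $\cl{W}$ to be any connected open substack of $\cl{U}$, of finite type, containing the image of $\cl{V}_n$. This proves Lemma \ref{surface}.
\bigskip

We will use two general facts about a smooth irreducible stack with affine stabilizers. A rational point lifts to some smooth chart \cite[Theorem 6.3]{LMB}. Moreover a dense open substack is a quotient by some $\GL_N$ \cite[Proposition 3.5.9]{Kr}. After shrinking, this substack therefore has a chart which is a variety, which has geometrically irreducible fibres, and to which all points lift without extension of their fields. We call this a \emph{generic chart}.

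\section{A Maximal Counterexample}\label{secmax}

We begin with a simple device for producing totally real points.

\begin{lemma}\label{div}
Let $Z$ be a smooth, projective, geometrically connected curve over a local field $F_v$, and let $I$ be a neighbourhood of a point $z_0\in Z(F_v)$. Then for all large $N$ there is a non-empty open subset of $|Nz_0|(F_v)$ whose members are sums of $N$ distinct points of $I$.
\end{lemma}

Let $g$ be the genus. The classes $z-z_0$ with $z\in I$ generate a semigroup with non-empty interior in the compact group ${\rm Jac}(Z)(F_v)$. It is therefore an open subgroup, and each of its elements is a sum of exactly $N'$ such classes, for all large $N'$. Choose three $g$-tuples in $I$ at which the sum map is a local isomorphism, and complete them to $N$ points with sum zero. Any two of the $N$ points can be moved freely, at the expense of one of the three tuples. We can thus make the points distinct, and the lemma follows.
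\bigskip

For the rest of this section and the next two we assume that the first assertion of Theorem \ref{T2} is false. There is then a number field $k$, a smooth, projective, geometrically connected curve $C$ over $k$, and a class $\alpha\in\Br(k(C))[2]$, whose index over $k\Qab(C)$ exceeds 2. By Zorn's Lemma there is a totally real algebraic field $M\supseteq\Qab\cap\R$, maximal subject to $\alpha$ having index greater than 2 over $\Omega(C)$, where
\[\Omega=kM(\sqrt{-1}).\]
Note that $\Omega$ is finite over $M$ and contains $\Qab$, so that it has cohomological dimension at most 1. We let $\Theta$ be the ramification locus of $\alpha$ on $C_\Omega$, and fix a cyclic lift of $\alpha$ to $H^2(\cl{C},\mu_2)$, for which we use the same letter.

If $M'/M$ is totally real and of odd degree then $\Omega\otimes_MM'$ has a factor of odd degree over $\Omega$. Such an extension does not change the index of $\alpha$, whence $M'=M$. It follows that every finite totally real Galois extension of $M$ has 2-power degree. It also follows that if $F\subset M$ is a number field, then \emph{every totally real extension of $F$ of odd degree embeds in $M$ over $F$}.

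We may apply Lemma \ref{div} at the real places, with $N$ odd, and use weak approximation in $|Nz_0|$. This shows that a smooth curve over $M$ with one $M$-point has infinitely many. In other words $M$ is a large field. By Pop \cite[Proposition 1.1]{Po}, a variety over $M$ with a point over $M((\ep))$ therefore has a point over $M$.

\begin{lemma}\label{quad}
Let $\Sigma$ be a finite set of rational primes. Then $M$ contains a totally positive non-square which is a square at every place above $\Sigma$.
\end{lemma}

The stack of special bundles on $\cl{C}$ is smooth, and is geometrically irreducible by Lemma \ref{curve}. Let $V$ be a generic chart. The localization $\Omega_v$ of $\Omega$ at a finite place contains the maximal unramified extension of $\Q_p$, and so is $C_1$. Then $\Omega_v(C)$ is $C_2$, so that $\alpha$ has index at most 2 over it. Lemma \ref{curve} gives an $\Omega_v$-point of the stack, and by smoothness we deduce that $V(\Omega_v)\not=\emptyset$.

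We descend the Weil restriction $R_{\Omega/M}V$ to a number field $F\subset M$. If $F$ is large enough it has points over $F_v$ for every $v$ above $\Sigma$, by compactness. It has points at the real places too, since $\Omega$ is totally imaginary. By Moret-Bailly's theorem \cite{MB} it then has a point over a Galois extension $F'/F$ in which all these places split completely. Now $\alpha$ has index at most 2 over $\Omega F'(C)$. Thus ${\rm Gal}(MF'/M)$ is a non-trivial 2-group, and a quadratic subextension provides the element we need.
\bigskip

We apply the lemma with $\Sigma$ empty, to produce an element $a$. We then let $\Sigma$ consist of 2 and the primes above which $a$ fails to be a unit, and produce a second element $b$. We put
\[c=ab\quad\mbox{and}\quad K=\Omega(\sqrt{a}).\]
By the maximality of $M$, the class $\alpha$ has index 2 over both $\Omega(\sqrt{a})(C)$ and $\Omega(\sqrt{b})(C)$, and index 4 over $\Omega(C)$. Moreover, if $F\subset M$ is a large enough number field, then
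\begin{equation}\label{ab}
\mbox{for every place $v$ of $F$, one of $a$ and $b$ is a square in some $F_v\Q_r$.}
\end{equation}
Indeed, outside $\Sigma$ the field $F_v(\sqrt{a})$ is unramified and of odd residue characteristic, and so lies in some $F_v\Q_r$.

\section{The First Deformation}

Our aim here is to lower the index of $\alpha$ by adding a class which comes from an elliptic curve over $M$.

\begin{lemma}\label{first}
There is an $\ep\in M\setminus\{0,\pm1\}$, a very ample line bundle $L$ on $C_\Omega$, and sections $\sigma_0,\sigma_1,\sigma_2$ of $L^4$ with $\sigma_1\sigma_2\not=0$, having the following property. Let
\begin{equation}\label{Ec}
E^{(c)}:\; cy^2=x(x+1)(x+\ep^2),
\end{equation}
and let $C'\subset E^{(c)}\times C_\Omega$ be the curve $\sigma_0+\sigma_1x+\sigma_2y=0$. Then $C'$ is smooth, geometrically connected, and \'etale over $C$ above $\Theta$, and $\alpha+(a,x)$ has index at most 2 over $\Omega(C')$.
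\end{lemma}

We first treat the nodal cubic given by $\ep=0$. Its smooth locus is the torus of invertible elements $u=m+n\sqrt{c}$ modulo scalars, with $x=N(u)/(cn^2)$. Since $\Br(\Omega)=0$ we have $(a,x)=(a,N(u))$.

By Albert's theorem $\alpha$ is a sum of two quaternion classes. Its Albert form is anisotropic over $\Omega(C)$ and isotropic over $K(C)$. Recalling that $-1$ is a square, we may therefore scale it to the shape $\langle 1,a\rangle\perp\phi$, where $\phi$ has dimension 4 and determinant $a$. We claim that
\[\psi=\langle 1,c\rangle\perp\phi\]
is isotropic. Over $\Omega(\sqrt{b})(C)$ it agrees with the Albert form, and so has a zero. If it were anisotropic it would then contain a multiple of $\langle 1,b\rangle$. The complement would have dimension 4 and determinant 1, and so would be universal. This is a contradiction, and the claim follows.

Over the completion at a point of $\Theta$ the form $\phi$ represents 1, since either it is isotropic or both its residue forms are binary. By weak approximation on $\psi=0$ there is thus an invertible $u\in\Omega(C)[\sqrt{c}]$, congruent to 1 at $\Theta$, such that $\phi$ represents $N(u)$. The sum of the Albert form and $\langle 1,a\rangle\otimes\langle 1,N(u)\rangle$ is then Witt equivalent to a form of dimension 4. Hence
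\[\alpha=(a,N(u))+[A]\]
for a quaternion algebra $A$, which must be a division algebra.

The equation $\Nrd(w)=u^{-1}$ is soluble in $A[\sqrt{c}]$. By weak approximation we may take a general solution which is close to the scalar $u^{-1/2}$ at each point of $\Theta$. Write $w=w_1(1+w_2\sqrt{c})$ with $w_1,w_2\in A$. Then $u'=1+w_2\sqrt{c}$ is a point of our torus over the quadratic field $\Omega(C)(w_2)$, and this field splits $A$. The product of $u$, $u'$ and the conjugate of $u'$ is a scalar, so that these three distinct points are collinear. At each of them $\alpha+(a,x)$ has index at most 2. Moreover all three specialize to the origin at every point of $\Theta$. We write the line through them as $\sigma_0+\sigma_1x+\sigma_2y=0$. After multiplying by a common factor we may take the $\sigma_j$ to be sections of $L^4$, with $L$ very ample, having no common zero on $\Theta$.

Now let $\ep$ be an indeterminate, and lift the $\sigma_j$ to general sections over $\Omega[[\ep]]$. We obtain a curve $C'$ over $\Omega((\ep))$ with the geometric properties in the lemma. The class $\alpha+(a,x)=[A]+(a,xN(u))$ has index at most 2 exactly when its Albert form is isotropic. According to Colliot-Th\'el\`ene, Parimala and Suresh \cite[Theorem 3.1]{CTPS}, a form in at least three variables over $\Omega((\ep))(C')$ is isotropic if it is so over the completion at every discrete valuation $\nu$. Any such $\nu$ is non-negative on $\Omega[[\ep]]$, and there are four cases.

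Suppose that $\nu$ restricts non-trivially to $\Omega(C)$, with centre outside $\Theta$. Then $\alpha$ vanishes over the completion, and only $(a,x)$ remains. If the centre is in $\Theta$, then the centre of $\nu$ on the model (\ref{Ec}) specializes to the origin of the nodal cubic. The class $(a,x)$ is unramified there, and hence vanishes over the completion, while $\alpha$ becomes a quaternion class. Next suppose that $\nu$ is trivial on $\Omega(C)$ and that $\nu(\ep)>0$. Then its centre is $u$ or $u'$, and our class is unramified with a specialization of index at most 2. Finally, if $\nu$ is trivial on $\Omega(C)$ and $\nu(\ep)=0$, the class is again unramified. The residue field is now finite over $\Omega((\ep))$, and over such a field every class of order 2 is a quaternion class.

Thus the Albert form is isotropic. The parameter $\ep$, the sections $\sigma_j$, and an isotropic vector of bounded degree are described, after Weil restriction, by finitely many equations and inequations over $M$. We have solved these over $M((\ep))$. They are therefore soluble over $M$, and Lemma \ref{first} follows.

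\section{The Second Deformation}\label{secdef}

We next describe a parameter space $\cl{P}=\cl{P}_1\times\cl{P}_2$ for Kummer surfaces.

A point of $\cl{P}_1$ over a field $F$ consists of a monic separable cubic $p$, a unit $\delta$ of $F[e]=F[x]/(p)$, and a square root of the norm of $\delta$. Let $E_1$ be the curve $Y^2=p(x)$. The square roots of $\delta$ with the given norm form a torsor $R$ under $E_1[2]$, whose class we call $\delta_1$. The Kummer map on $E_1^{(d)}$ sends $(x,y)$ to $d(x-e)$.

To define $\cl{P}_2$ we fix an odd integer $n=2m+1$. A point consists of a connected nodal curve $\Lambda$ of arithmetic genus 0 and degree $n$ spanning $\proj^n$, an effective divisor of degree 2 in its smooth locus, and a section $g$ of $\cl{L}^2$. Here $\cl{L}$ is the line bundle of the divisor, and we write $q$ for its canonical section. We require $g$ to have just four zeros, all simple, at smooth points where $q\not=0$. Let $T\to\Lambda$ be the double cover $z^2=g$. When $\Lambda$ is smooth it is a projective line, and $T$ is a 2-covering of its Jacobian $E_2$. Its class $\delta_2\in H^1(F,E_2[2])$ is that of the zero scheme of $g$, and $\delta_2$ comes from $E_2^{(d)}(F)$ exactly when $dz^2=g$ has an $F$-point.

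Both $\cl{P}_1$ and $\cl{P}_2$ are smooth and geometrically irreducible, and the invariants $j_i=j(E_i)$ are morphisms $\cl{P}_i\to\proj^1$.

Our base point $\varpi_0\in\cl{P}(M)$ is the following. We take
\[p(x)=x(x+1)(x+\ep^2),\qquad \delta=(1,a,a),\]
with $\ep$ as in Lemma \ref{first}, the square root of the norm being $a$. We take $\Lambda$ to be a chain of lines $\Lambda_{-m},\ldots,\Lambda_m$, in which $\Lambda_0$ is defined over $M$, while $\Lambda_j$ and $\Lambda_{-j}$ are conjugate over $M(\sqrt{a})$. The section $q$ has one zero on each end of the chain. On the inner components we put $g=cq^2$. On $\Lambda_m$ we put $g=c(1-s^2)q^2$, where the coordinate $s$ is 0 at the node and $\infty$ at the zero of $q$.

\begin{prop}\label{geom}
For a suitable $m$ there is an algebraic stack $\cl{W}'$ of finite type over $M$, with affine stabilizers, and a smooth morphism $\cl{W}'\to\cl{P}$, with the following properties. The generic fibre is geometrically irreducible, and there is an $M$-point above $\varpi_0$. If $\varpi$ is the image of any $M$-point, there is no smooth point $s\in\Lambda(M)$ with $d=g(s)\not=0$ such that $\delta_1$ comes from $E_1^{(d)}(M)$.
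\end{prop}

\subsection{The surfaces}

Blow up the sixteen fixed points of $(Y,z)\mapsto(-Y,-z)$ on $E_1\times T$, and let $\cl{S}$ be the quotient by this involution. The fibre of $\cl{S}$ over a point $s\in\Lambda$ with $g(s)=d\not=0$ is $E_1^{(d)}$. Let $G\subset\cl{S}$ be the union of the twelve exceptional curves belonging to non-zero points of $E_1[2]$.

Consider the vector bundle over $\cl{P}_\Omega$ whose points are given by sections $\sigma_0,\sigma_1,\sigma_2$ of $L^4$ on $C$, and a section $\tau_*$ of $L$ on $R\times C$. We write $\tau$ for the norm of $\tau_*$, which is a section of $L^4$ on $C$. The equation
\begin{equation}\label{Gam}
(cq^2-g)\tau+g\sigma_0+g\sigma_1x+qz\sigma_2Y=0
\end{equation}
defines an invariant divisor on $E_1\times T\times C$, of degree 3 on $E_1$. Its local equation is even at the fixed points belonging to non-zero points of $E_1[2]$, and odd at the other four. We pull it back to the blow-up and subtract the latter four exceptional divisors. It then descends to a Cartier divisor $\Gamma\subset\cl{S}\times C$.

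Let $b_0$ be a point above $\varpi_0$ at which the $\sigma_j$ are those of Lemma \ref{first}, and at which $\tau$ has only simple zeros, none in $\Theta$. Over an inner component $\Lambda_j$ the surface $\Gamma_{b_0}$ is then $C'\times\Lambda_j$. Since $\sigma_1\sigma_2\tau\not=0$, no component of $\Gamma_{b_0}$ lies over a point of $\Lambda$. The part over $\Lambda_m$ is therefore integral, its fibre at the node being $C'$. Thus, over a suitable neighbourhood $\cl{B}$ of $b_0$, the family $\Gamma$ is of the kind considered in Lemma \ref{surface}. We may assume that our conditions on $\sigma_1,\sigma_2$ and $\tau$ persist on $\cl{B}$.

The geometric generic fibre of $\Gamma$ is integral, by the argument just given. Its fibre over a point of $\Theta$ is a general member of the linear system on $\cl{S}$ spanned by $q^2$, $g$, $gx$ and $qzY$. This system has no fixed component and has 2-dimensional image. That fibre is therefore integral too, by Bertini's theorem.

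\subsection{The gerbe}

Outside $G$, the divisor of the rational section $g\cdot(x-e)$ of $\cl{L}^2$ is twice a Cartier divisor. The section therefore defines a class in $H^1(-,\mu_2)$ on the cubic cover of $\cl{S}\setminus G$ on which $e$ is defined. We put
\[\beta={\rm cor}\big(\delta\cup(g\cdot(x-e))\big)\in H^2(\cl{S}\setminus G,\mu_2).\]
On a fibre $E_1^{(d)}$ its Brauer class corresponds, under $\Br(E_1^{(d)})=H^1(\Omega,E_1^{(d)})$, to the image of $\delta_1$. It vanishes if $\delta_1$ comes from $E_1^{(d)}(\Omega)$.

Along an exceptional curve belonging to the root $e'$, the order of $g\cdot(x-e)$ is odd exactly when $e\not=e'$. Since the norm of $\delta$ is a square, the residue of $\beta$ there is $\delta(e')$. On the other hand (\ref{Gam}) shows that $\Gamma$ meets $G\times C$ transversally, in
\[D=G\times\{\tau=0\}.\]
A simple zero of $\tau$ lifts uniquely to a zero of $\tau_*$. Hence $D$ maps to $R$, and $\delta$ is a square on $D$. By the Gysin sequence $\beta$ now extends from $\Gamma\setminus D$ to $\Gamma$. We fix an extension of its gerbe, and put $\gamma=\alpha+\beta$ on $\cl{X}=\Gamma\times_C\cl{C}$. This class is cyclic.

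Over any field for which $\delta$ is a square, there is a $\beta$-twisted line bundle $\cl{N}$ with trivial square on the complement of $D$. It extends across $D$, where $\Gamma$ is smooth, and then $\cl{N}^2=\cl{O}(D')$ with $D'$ supported on $D$. Together with Tsen's theorem for $\alpha$, this gives a $\gamma$-twisted line bundle on the geometric generic fibre.

\subsection{The special bundle}

Put $\cl{C}'=C'\times_C\cl{C}$. The Brauer class of $\gamma$ on $\cl{C}'$ is
\[\alpha+\big(a,(x+1)(x+\ep^2)\big)=\alpha+(a,x).\]
Lemmas \ref{curve} and \ref{first} therefore give a special bundle $V'$ on $\cl{C}'$. Over $K$ we also have a special $\alpha$-twisted bundle $V$ on $\cl{C}_K$, and $\delta$ is a square. By Lemma \ref{curve} we may join $V'_K$ to $V\otimes\cl{N}$ by a chain of special bundles on $\cl{C}'_K\times\proj^1$. We choose $m$ so that this chain has $m-1$ links. Nothing in this paragraph depends on $m$, so that the choice is legitimate.

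On the part of $\cl{X}_{b_0}$ over $\Lambda_m$ the bundle $V\otimes\cl{N}$ has determinant $\cl{O}(D')$. Each component of $D$ lies over a closed point of $C\setminus\Theta$, so that the bundle has a rank one quotient along it. We take the kernel of such quotients along the components of odd multiplicity in $D'$, and then tensor with the line bundle of a divisor supported on $D$. This produces a special bundle, and does not alter the restriction to the node.

We now place the pull-back of $V'$ over $\Lambda_0$, the links of the chain over $\Lambda_1,\ldots,\Lambda_{m-1}$, the bundle just constructed over $\Lambda_m$, and the conjugates of these over $\Lambda_{-1},\ldots,\Lambda_{-m}$. They glue to a twisted bundle on $\cl{X}_{b_0}$, defined over $\Omega$. Its determinant is trivial, since $\Lambda$ is a tree and $C'$ is geometrically connected.

Lemma \ref{surface} now provides a stack $\cl{W}$, smooth over $\cl{P}_\Omega$ with geometrically irreducible generic fibre. We let $\cl{W}'$ be its Weil restriction along $\cl{P}_\Omega\to\cl{P}_M$. It remains to check the last assertion of the proposition. An $M$-point of $\cl{W}'$ gives a point $b\in\cl{B}(\Omega)$ above $\varpi$, and a twisted sheaf of rank 2 on $\cl{X}_b$. Suppose that a point $s$ of the forbidden kind exists. Over $s$ and the generic point of $C$, the equation (\ref{Gam}) cuts out a divisor of degree 3 on $E_1^{(d)}$, and this contains a point of odd degree. The Brauer class of $\beta$ vanishes at that point, and the sheaf is locally free there. Thus $\alpha$ has index at most 2 over an extension of $\Omega(C)$ of odd degree, and hence over $\Omega(C)$. This contradiction establishes Proposition \ref{geom}.

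\section{Heegner Points Modulo 2}

In this section and the next we work under the hypotheses of Theorem \ref{T3}, and our notation is independent of that used so far. Let $(E,\delta)$ be one of the pairs $(E_i,\delta_i)$, let $E^*$ be the other curve, and put $V=E[2]$ and $G_F={\rm Gal}(\overline{F}/F)$. We say that $g\in G_F$ is \emph{silent} for $E$ if it acts on $V$ with order 3. We say that $g$ is \emph{admissible} if it acts on $V$ with order 2, has $\delta(g)\in(g-1)V$, and is silent for $E^*$. The same words apply to unramified primes, through their Frobenius elements.

Let $S$ be a finite set of places containing the infinite and dyadic places, and those at which one of the curves has bad reduction or one of the $\delta_i$ is ramified. By the \emph{primes of} $d\in F^\times$ we mean those outside $S$ at which $d$ has odd valuation. Let $\Delta$ be the Galois group of the maximal extension of exponent 2 unramified outside $S$. Suppose that we prescribe square classes $d_v$ for $v\in S$. By class field theory, a finite set of primes is the set of primes of some $d$ in these classes exactly when its Artin symbol takes a certain value $\xi\in\Delta$. If $S$ generates the class group, such a $d$ is unique up to squares. The root number of $E^{(d)}$ depends only on the $d_v$.

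\begin{prop}\label{heeg}
Suppose that the classes $d_v$ give root number $-1$. Then we can enlarge $S$, prescribing unit classes at the new places, and find admissible primes $\fr{p}_1,\ldots,\fr{p}_s\notin S$, where $s\ge 0$, with the following property. There exist elements $d$ in the prescribed classes whose primes consist of $\fr{p}_1,\ldots,\fr{p}_s$ together with primes silent for $E$, and $E^{(d)}(F)$ is infinite for every such $d$.
\end{prop}

\subsection{Reduction at an inert prime}

We use the theorem of Friedberg and Hoffstein \cite[Theorem B]{FH}. Among the twists with prescribed classes at $S$ it provides infinitely many with $L(1)\not=0$ if the root number is $+1$, and infinitely many with $L'(1)\not=0$ if it is $-1$. Since $j(E)$ is not integral we may twist to obtain multiplicative reduction at some place, and an unramified twist there changes the root number. Hence there is a twist $A=E^{(d^*)}$, multiplicative at that place, with $L(A,1)\not=0$, and with $d^*d_v<0$ at every real place. The group $A(F)$ is finite, by Zhang \cite[Theorem A]{Zh}. We enlarge $S$ to contain the primes of $d^*$ and to generate the class group, putting $d_v=1$ at the new places.

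Any $d$ in the prescribed classes is $-d^*n$ with $n$ totally positive, and $E^{(d)}$ is the twist of $A$ by the CM field $F(\sqrt{-n})$. We choose one such $n_0$ for which the twist has $L'(1)\not=0$, and for which $K_0=F(\sqrt{-n_0})$ is ramified somewhere outside $S$. We then apply the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ}, with the test vectors of Gross and Prasad \cite{GP} outside $S$. It gives a Shimura curve $X$, of maximal level and with split quaternion algebra outside $S$, and a map $f:X\to A$ over $F$. It also gives an orbit of CM points under the finite id\`eles of $K_0$, with maximal order outside $S$, over which $f$ sums to a point $P\in A(K_0)$ of infinite order. We may shrink the level at $S$ so that all stabilizers are central. After multiplying $f$ by an integer we may also assume that the centre acts trivially on it, and that $T_{\fr p}f=a_{\fr p}f$ for all $\fr{p}\notin S$, where $a_{\fr p}$ is the trace of Frobenius on $A$.

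The point $P_0=P-\overline{P}$ has infinite order. By assumption (i), and since complex conjugation has determinant $-1$, there is a $\sigma\in G_F$ acting on the Tate module $T_2A$ by interchanging two basis vectors, and with
\begin{equation}\label{sig}
\delta(\sigma)\notin(\sigma-1)V.
\end{equation}
As $K_0$ is ramified outside $S$ we may take $\sigma$ to be non-trivial on $K_0$. Let $\kappa$ be the Kummer cocycle of $P_0$, with values in $T_2A$. If $h$ fixes $K_0$, $T_2A$ and the splitting field of $\delta$, then
\[\kappa\big((h\sigma)^2\big)=\kappa(\sigma^2)+(1-\sigma)\kappa(h).\]
These $\kappa(h)$ form an open subgroup of $T_2A$, by Kummer theory, and so we may assume that $\kappa(\sigma^2)\not=0$. We now choose a prime $\fr{q}\notin S$, at which $n_0$ is a unit, whose Frobenius is sufficiently close to $\sigma$. Then $\fr{q}$ is inert in $K_0$, and the reduction of $P_0$ has even order. From now on $\sigma$ denotes a Frobenius element at $\fr{q}$. It still acts on $V$ with order 2 and satisfies (\ref{sig}).

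We recall the structure of $X$ modulo $\fr{q}$, for which see Carayol \cite[\S 11]{Ca1} and Cornut and Vatsal \cite[\S 3]{CV}. The supersingular points form a set $B^\times\backslash\widehat{B}^\times/U$. Here $B$ is the totally definite quaternion algebra obtained by changing the invariant at $\fr{q}$, the hat denotes finite ad\`eles, and $U_{\fr q}$ is the group of units of $B_{\fr q}$. This identification respects the Hecke operators away from $\fr{q}$, and Frobenius acts through a uniformizer $\Pi$ of $B_{\fr q}$, up to the centre. If $K\subset B$ is a quadratic field in which $\fr{q}$ is inert, then up to the action of $\Pi$ the $\widehat{K}^\times$-orbits in $K^\times\backslash\widehat{B}^\times/U$ are the reductions of the orbits of CM points with conductor prime to $\fr{q}$. The local embeddings away from $\fr{q}$ are preserved.

Let $\ell$ be a homomorphism from the geometric points of $A$ modulo $\fr{q}$ to $\Q_2/\Z_2$ which does not kill $P_0$. On supersingular points $\ell\circ f$ takes values in a finite subgroup, which we identify with $\Z/2^k\Z$. We lift these values to integers, producing a function $\phi_0$, and put $\phi(g)=\phi_0(g)-\phi_0(g\Pi)$. Then $\phi$ is invariant under the centre, and
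\begin{equation}\label{phi}
\phi(g\Pi)=-\phi(g),\qquad T_{\fr p}\phi\equiv a_{\fr p}\phi\pmod{2^k}.
\end{equation}
The sum of $\phi$ over a $\widehat{K}^\times$-orbit is congruent to $\pm\ell(P_K-\overline{P_K})$, where $P_K\in A(K)$ is the corresponding Heegner point. Since $A(K)$ has no 2-torsion, \emph{the twist of $A$ by $K$ has positive rank if this sum is not divisible by $2^k$}.

\subsection{A trace}

At each finite $v\in S$ let $\iota_v\in B_v$ be the image of $\sqrt{-n_0}$ under the embedding used to define $P$, and let $\iota_{\fr q}\in B_{\fr q}$ be any square root of $-n_0$. At these places choose ideals $I_v$ so small that $1+I_v$ consists of squares, lies in $U_v$, and does not contain $-1$. By Chevalley's theorem \cite{Ch} there are ideals $I_v$ at a further finite set $S_1$ of primes, where $n_0$ is a unit, with the following property. Every unit of $F$ which lies in $1+I_v$ for all $v\in S_1$ is the square of a unit lying in $1+I_v$ for all finite $v\in S\cup\{\fr{q}\}$. For $v\in S_1$ we choose $\iota_v\in U_v$ with square $-n_0$, and we note that $\iota_v$ and $-\iota_v$ are conjugate in $U_v$.

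We now add $\fr{q}$ and $S_1$ to $S$, with the classes $d_v=-d^*n_0$. For finite $v\in S$ we define the compact open set
\[C_v=\{u^{-1}(t+y\iota_v)u:\; u\in U_v,\; t\in I_v,\; y\in 1+I_v\}.\]
Let $U'\subset U$ be an open normal subgroup, equal to $U$ outside $S$, under which each $C_v$ is bi-invariant. We arrange that the scalars in $U'_v$ are $\pm(1+I_v)$ for $v\in S_1$, and $1+I_v$ for the other finite $v\in S$. Put $Z=F^\times\cap U'$, so that $-1\notin Z$.

The Hecke algebra outside $S$ is spanned by the operators $T=S_{\fr a}T(\fr{n})$. Here $S_{\fr a}$ is the scalar operator of a fractional ideal $\fr{a}$, and $T(\fr{n})$ is the characteristic function of the integral matrices with determinant ideal $\fr{n}$. Let $h_T$ be the product of $T$ with the characteristic functions of the $C_v$. For $\gamma\in B\setminus F$ we put
\[O(\gamma,T)=\sum_{g\in F(\gamma)^\times\backslash\widehat{B}^\times/U}\phi(g)h_T(g^{-1}\gamma g).\]
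Consider the operator $h_T$ followed by multiplication by $\phi$, acting on functions on $B^\times\backslash\widehat{B}^\times/U'$. On computing its diagonal entries we find that its trace is a fixed positive multiple of
\[\Lambda(T)=\sum_\gamma O(\gamma,T),\]
where $\gamma$ runs over the non-scalar conjugacy classes, modulo $Z$.

Write $\gamma=t+x$, with $t\in F$ and $x$ of trace zero. The local conditions on $g^{-1}\gamma g$ separate into conditions on $t$, on the norm of $\gamma$, and on $g^{-1}xg$. Thus if $O(\gamma,T)$ is non-zero it equals $O(x,T')$ for some $T'=S_{\fr a}T(\fr{n}')$. Moreover $t+x$ and $-t+x$ contribute equally, and they lie in different classes when $t\not=0$, since $-1\notin Z$.

A class with $t=0$ is determined by the norm $n$ of $x$. For it to contribute, $n$ must lie in $n_0(1+I_v)^2$ at the finite places of $S$, and must generate $\fr{a}^2\fr{n}$ elsewhere. By the choice of $S_1$, two such values of $n$ differ by an element of $Z^2$. Thus at most one class with $t=0$ contributes. When $\fr{n}$ is square-free, $O(x,T)$ is the sum of $\phi$ over a single orbit, with maximal order outside $S$.

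Let $2^e$ be the largest power of 2 dividing all the integers $O(x,S_{\fr a}T(\fr{n}))$ with $x$ of trace zero. The case $n=n_0$ shows that $e<k$. We conclude that $\lambda=2^{-e}\Lambda$ is integral, and that
\begin{equation}\label{lam}
\lambda(S_{\fr a}T(\fr{n}))\equiv 2^{-e}O(x,S_{\fr a}T(\fr{n}))\pmod{2},
\end{equation}
the right-hand side being zero if there is no suitable $x$. From now on we regard $\lambda$ as taking values in $\FF_2$. It is not identically zero.

Suppose that $T=S_{\fr a}T(\fr{n})$ and $\fr{p}\nmid\fr{n}$. The same $x$ serves for $S_{\fr p}T$ and for $T(\fr{p}^2)T$. The first sum runs over lattices of conductor 1 at $\fr{p}$, and the second over those of conductor 1 or $\fr{p}$. A lattice of conductor $\fr{p}$ has one neighbour of conductor 1, while a lattice of conductor 1 has none or two. Hence (\ref{phi}) gives
\[O(x,T(\fr{p}^2)T)\equiv(a_{\fr p}\pm1)O(x,S_{\fr p}T)\pmod{2^k}.\]
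Since $T_{\fr p}^2=T(\fr{p}^2)+N(\fr{p})S_{\fr p}$, we deduce that
\begin{equation}\label{sq}
\lambda(T_{\fr p}^2T)=a_{\fr p}\lambda(S_{\fr p}T).
\end{equation}

We now look at the trace spectrally. By (\ref{phi}), an automorphic representation $\pi$ can contribute only if $\pi_{\fr q}$ is isomorphic to its twist by the unramified quadratic character. Thus $\lambda$ factors through the Hecke algebra $\mathbb{T}$, over $\Z_2$, of these representations. They correspond to Hilbert cusp forms of parallel weight 2. Their Galois representations \cite{Ca2} give a trace $t:G_F\to\mathbb{T}$, unramified outside $S$, with $t(\Frob_{\fr p})=T_{\fr p}$, the corresponding determinant being $N(\fr{p})S_{\fr p}$. By local-global compatibility, the condition on $\pi_{\fr q}$ implies that
\begin{equation}\label{tq}
t(\sigma)=0.
\end{equation}

\subsection{Completion of the proof of Proposition \ref{heeg}}

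Let $R_0$ be the quotient of $\mathbb{T}\otimes\overline{\FF}_2$ by the largest ideal in the kernel of $\lambda$. It is non-zero and finite-dimensional. By Chebotarev's theorem it is spanned by the $S_{\fr a}T(\fr{n})$ with $\fr{n}$ square-free and prime to any given ideal. Hence (\ref{sq}) shows that $T_{\fr p}^2=a_{\fr p}S_{\fr p}$ in $R_0$.

The span of the $S_{\fr a}$ contains an element $\theta\not=0$ with $S_{\fr a}\theta=\omega(\fr{a})\theta$ for all $\fr{a}$. Here $\omega$ is a ray class character with values in $\overline{\FF}_2^{\times}$, which necessarily has odd order. Let $R$ be the quotient of $R_0$ by the annihilator of $\theta$. The functional $\lambda'(r)=\lambda(\theta r)$ kills no non-zero ideal of $R$. Moreover $R$ is generated by the values of $\tau=\omega^{-1/2}t$, and
\[\tau(g)^2=\left\{\begin{array}{ll}1,&\mbox{if $g$ is silent for $E$,}\\ 0,&\mbox{otherwise.}\end{array}\right.\]
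Thus $R$ is local, and every element of its maximal ideal has square zero. The residual trace is that of the absolutely irreducible representation $\overline{\rho}$ on $V$. By Carayol \cite{Ca3} it follows that $\tau$ is the trace of a lift $\rho:G_F\to\SL_2(R)$ of $\overline{\rho}$.

By (\ref{lam}) and Chebotarev's theorem, $\lambda'(\tau(g_1)\cdots\tau(g_m))$ vanishes unless the product of the $g_j$ has image $\xi$ in $\Delta$. It follows that $R$ is graded by $\Delta$, the degree of $\tau(g)$ being the image of $g$. Let $\Delta_+\subset\Delta$ be the kernel of the sign character of $\overline{\rho}(G_F)=S_3$. This is the set of images of silent elements.

Let $J$ be the ideal generated by the $\tau(g)$ with $g$ admissible. We claim that the graded pieces of $R/J$ have dimension 1 for degrees in $\Delta_+$, and vanish for the other degrees. Each degree in $\Delta_+$ contains a unit, so that it is enough to prove that $\dim R/J\le\#\Delta_+$. Since squares vanish in the maximal ideal, this will follow if the tangent space of $R/J$ has dimension at most the rank of $\Delta_+$.

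A tangent vector gives a deformation $(1+\ep z)\overline{\rho}$, where $z$ is a cocycle with values in the matrices of trace zero. Over $\FF_2$ these matrices are the direct sum of the scalars and a copy of $V$, spanned by the three involutions in $\GL_2(\FF_2)$. Write $z=\chi+z'$ accordingly. The derivative of $\tau(g)$ is then $\chi(g)$ if $g$ is silent, and is 0 if $g$ acts trivially on $V$. If $g$ acts with order 2 it is the class of $z'(g)$ modulo $(g-1)V\otimes\overline{\FF}_2$.

We expand $z'$ in a basis for $\overline{\FF}_2$ over $\FF_2$, and let $\eta\in H^1(F,V)$ be one of its components. Then $\eta(g)\in(g-1)V$ for every admissible $g$, and also for $g=\sigma$, by (\ref{tq}). In view of (\ref{sig}) we have $\eta\not=\delta$. Let $H$ be the kernel of the action of $G_F$ on $V\oplus E^*[2]$, so that $G_F/H=S_3\times S_3$ and $H^1(G_F/H,V)=0$. If $\eta$ were non-zero then $(\delta,\eta):H\to V^2$ would be surjective, and there would be an admissible $g$ with $\eta(g)\notin(g-1)V$. Hence $\eta=0$. The tangent vector is therefore determined by the restriction of the homomorphism $\chi$ to $\Delta_+$, and the claim follows.

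Since $J$ is nilpotent there is a non-zero product $r=\tau(g_1)\cdots\tau(g_s)$, with admissible $g_j$, for which $s\ge0$ is maximal. Then $rJ=0$, so that $r'\mapsto\lambda'(rr')$ is a non-zero functional on $R/J$. It is supported in a single degree, which must lie in $\Delta_+$. By our claim it is non-zero on every unit of that degree.

We choose distinct primes $\fr{p}_j$ whose Frobenius elements are close to the $g_j$. The degree just described is exactly the Artin symbol that the silent primes of $d$ must have. Thus elements $d$ of the kind described in the proposition exist. For any one of them the product $\fr{n}$ of its primes has $\lambda'(T(\fr{n}))\not=0$, whence $\lambda(S_{\fr a}T(\fr{n}))\not=0$ for some $\fr{a}$. By (\ref{lam}) the sum of $\phi$ over an orbit for the field $F(x)=F(\sqrt{dd^*})$ is then not divisible by $2^k$. Hence $E^{(d)}(F)$ is infinite, and Proposition \ref{heeg} is proved.

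\section{Proof of Theorem \ref{T3}}

We take $S$ as in the previous section, containing $w$, and use the classes $d_v$ of assumption (iii). At the two places in assumption (ii) we are free to change them. At $w$ we choose a class for which one of the twisted curves has multiplicative reduction. A further unramified twist changes the root number of that curve only, since the other has even conductor exponent at $w$. A change of sign at the real place changes both root numbers. We can therefore make both equal to $-1$.

Apply Proposition \ref{heeg} to $E_1$, producing primes $\fr{p}_j$. Add these to $S$, with the local classes of some $d$ allowed by the proposition. Then apply it to $E_2$, producing primes $\fr{p}'_j$. We now want an element $d_0$ in the prescribed classes whose primes consist of the $\fr{p}'_j$ and one further prime, silent for both curves. The Artin symbol required of this prime is killed by the sign character of $E_2[2]$, by the existence statement for $E_2$. It is also killed by the sign character of $E_1[2]$, by the existence statement for $E_1$ and the fact that the $\fr{p}'_j$ are silent for $E_1$. Every element of $\Delta$ killed by both characters is the image of an element silent for both curves. Thus $d_0$ exists.

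The class $\delta_i$ lies in the 2-Selmer group ${\rm Sel}_i$ of $E_i^{(d_0)}$. At the original places of $S$ this holds by the choice of the $d_v$. At a prime admissible for $E_i$ the class is locally trivial, and at a prime silent for $E_i$ the local $H^1$ vanishes. At all other places the twist has good reduction and $\delta_i$ is unramified.

We next use Morgan's formula \cite[\S\S 2--3]{Mo} for the variation of the Cassels--Tate pairing. Let $a,b$ be cocycles representing elements of ${\rm Sel}_i$, write $e_2$ for the Weil pairing with values in $\FF_2$, and choose a cochain $\gamma$ whose coboundary is $a\cup b$. For $g$ silent for $E_i$ put
\[\psi_{a,b}(g)=\gamma(g)+e_2\big((g-1)^{-1}a(g),b(g)\big).\]
Suppose that $d_1$ is a square at every place of a sufficiently large finite set $\Sigma$, and that $F(\sqrt{d_1})$ is ramified at just one prime $\fr{l}$, which is silent. Then twisting by $d_1$ leaves the Selmer group unchanged, and alters the Cassels--Tate pairing of $a$ and $b$ by $\psi_{a,b}(\Frob_{\fr l})$. Such a $d_1$ exists whenever $\fr{l}$ splits in every quadratic extension unramified outside $\Sigma$.

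Choose bases for ${\rm Sel}_1$ and ${\rm Sel}_2$, of sizes $n_1$ and $n_2$. The modules $E_i[2]$ are absolutely simple and non-isomorphic. With $H$ as before, the bases therefore give a surjection
\[H\to E_1[2]^{n_1}\times E_2[2]^{n_2}.\]
If we multiply $g$ by the commutator of $h,h'\in H$, then $\psi_{a,b}(g)$ changes by
\[e_2\big(a(h),b(h')\big)+e_2\big(a(h'),b(h)\big).\]
We can thus alter $\psi_{a,b}(g)$ for any one pair of distinct basis elements, without affecting the other pairs or the image of $g$ in any abelian quotient. By Chebotarev's theorem we may then choose $\fr{l}$, silent for both curves, so that for $d=d_0d_1$ the Cassels--Tate pairings on ${\rm Sel}_1$ and ${\rm Sel}_2$ are any alternating forms we please. We choose forms whose kernels are contained in $\{0,\delta_1\}$ and $\{0,\delta_2\}$ respectively.

Proposition \ref{heeg} applies to $d$ for both curves, so that each $E_i^{(d)}(F)$ is infinite. Its Kummer image is therefore a non-zero subgroup of the kernel of the pairing, and must contain $\delta_i$. This completes the proof of Theorem \ref{T3}.

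\section{Deduction of Theorems \ref{T1} and \ref{T2}}

We return to the situation of Sections \ref{secmax} to \ref{secdef}, and look for a point of $\cl{W}'$ to which Theorem \ref{T3} applies. We say that a point of $\cl{P}$ is \emph{split} over a field if $R$ and the zero scheme of $g$ both have points there. We say that it is \emph{soluble} if there is a smooth point $s$ of $\Lambda$, with $d=g(s)\not=0$, such that $\delta_1$ comes from a point of $E_1^{(d)}$. Over a local field both are open conditions. A point of $\cl{P}$ over a totally real number field $F$ will be called \emph{good} if
\begin{enumerate}
\item[(a)] it is split at every real place;
\item[(b)] for every finite place $v$ it is soluble over some $F_v\Q_r$;
\item[(c)] there is a place $w\nmid 6$ at which it is split, and at which $j_1$ is integral while $j_2$ is non-integral or infinite.
\end{enumerate}

The point $\varpi_0$ is good over any large enough $F\subset M$. Indeed it is split wherever $a$ is a square, and has $j_2=\infty$, which gives (a) and (c). For (b) we use (\ref{ab}) and take $s$ on $\Lambda_0$, so that $d=c$. If $a$ is a square then $\delta_1$ vanishes. If $b$ is a square then $\delta_1$ is the class $(1,c,c)$ of the point $(0,0)$ on (\ref{Ec}).

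\begin{lemma}\label{move}
Let $W$ be a smooth irreducible variety over a totally real number field $F$, with a smooth morphism to $\cl{P}$, and let $w_0\in W(F)$ have good image. Then any dense open subset of $W$ contains a closed point of odd degree, with totally real residue field $F_1$, whose image is good and has $\Lambda$ smooth and $j_1$ non-integral. If the generic fibre of $W\to\cl{P}$ is geometrically irreducible, we may arrange further that the Galois group of $F_1(\mu_3,\mu_{2^\infty})$ maps onto
\[\cl{G}=\prod_{i=1,2}\big(E_i[2]\rtimes\SL_2(\Z/24\Z)\big).\]
\end{lemma}

Take projective closures of $\cl{P}_1$ and $\cl{P}_2$. In their product choose a general complete intersection curve of large degree through the image of $w_0$. It avoids the product of the two boundaries, which has codimension at least 2. In its inverse image in $W$ choose a general curve through $w_0$, and let $Z$ be its smooth completion. The geometric monodromy group over the part of $\cl{P}$ where $\Lambda$ is smooth is the whole of $\cl{G}$. In the second part of the lemma the same is therefore true for $Z$, by Bertini's theorem.

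There is a finite set $S$ of places outside which every closed point of $Z$ reduces into $\cl{P}_1$ or into $\cl{P}_2$. At such a place one of the torsors $\delta_1,\delta_2$ is unramified, and so becomes trivial when we adjoin some $\Q_r$. This implies solubility. For if $\delta_1=0$ any $s$ will do. If $\delta_2=0$ then $g$ has a simple zero, and so takes values in every square class. On the other hand $\delta_1$ comes from some twist, since its 2-covering is a double cover of a conic, which has a point when $r$ is large.

We enlarge $S$ to contain the real and dyadic places and the place $w$. At each $v\in S$ we apply Lemma \ref{div}, with $N$ odd, to a neighbourhood of $w_0$ on which the relevant conditions among (a), (b) and (c) persist. At one further prime, split in the field of definition of a pole of $j_1$, we ask that the divisor should contain a rational point close to that pole. These are non-empty open conditions on $|Nw_0|$ at finitely many places.

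Consider pairs consisting of a divisor in $|Nw_0|$ and a point lying over it on $Z$, or, in the second part of the lemma, on the $\cl{G}$-cover of $Z$. They form a geometrically irreducible variety, finite over $|Nw_0|$. The extension $F(\mu_3,\mu_{2^\infty})/F$ has finitely generated Galois group, so that each of its Hilbert sets contains a Hilbert set of $F$ \cite[Proposition 16.11.1]{FJ}. Since Hilbert sets satisfy weak approximation, there is a divisor which meets our local conditions and whose fibre is irreducible over $F(\mu_3,\mu_{2^\infty})$. This divisor is the closed point required for Lemma \ref{move}.
\bigskip

We descend the stack $\cl{W}'$ of Proposition \ref{geom} to a number field in $M$. We apply the first part of the lemma to a chart through the point above $\varpi_0$, obtaining a good point in the image of a generic chart. We then apply the second part to the generic chart. Both extensions are totally real and of odd degree, and so embed in $M$. We thus have a good point of $\cl{W}'$ over a number field $F_1\subset M$.

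Now let $F=F_1\Q_r\subset M$, with $r$ large. The 3-division representations of $E_1$ and $E_2$ have image $\SL_2(\FF_3)$ over $F(\mu_3)$. The curves are therefore modular, by Freitas, Le Hung and Siksek \cite[Theorem 3]{FLS}. Assumption (i) of Theorem \ref{T3} holds because the kernel of reduction modulo 8 lies in the Frattini subgroup of $\prod_i(E_i[2]\rtimes\SL_2(\Z_2))$. Assumption (ii) follows from (a) and (c). Assumption (iii) holds with $d_v=1$ at almost all places of $F_1$, and (a) and (b) deal with the rest once $r$ is large.

We obtain a $d\in F^\times$ for which $\delta_1$ comes from $E_1^{(d)}(F)$, and for which $dz^2=g$ has an $F$-point. Since $\delta_2\not=0$ this point has $z\not=0$. Its image $s\in\Lambda(F)$ then contradicts Proposition \ref{geom}. This proves the first assertion of Theorem \ref{T2}.

If $\alpha\in\Br(L)$ has order $2^h$ then $2^{h-1}\alpha$ is now split by a quadratic extension of $L$, which is a field of the same kind. By induction $\alpha$ has index $2^h$. A nonsingular form in five variables whose even Clifford algebra has index at most 2 is a neighbour of a 3-fold Pfister form. Such Pfister forms are hyperbolic over $L$, so that the form is isotropic. Theorem \ref{T2} follows.

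Finally, let $Q_1$ and $Q_2$ be forms in $n\ge 2m+3$ variables over $k$. By Theorem \ref{T2} the form $Q_1+tQ_2$ vanishes on a space of dimension $m$ over $k\Qab(t)$. By the theorem of Amer \cite{Am}, found independently for $m=1$ by Brumer \cite{Br}, the forms $Q_1$ and $Q_2$ then vanish on a common space of dimension $m$ over $k\Qab$. This space is defined over some $k(\zeta)$, and Theorem \ref{T1} is proved.

\end{document}
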